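\documentclass[english,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\up}{^{\uparrow}}
\allowdisplaybreaks[1]

\begin{document}
\title{The Uncomputability of the Reliability Function of Discrete
Memoryless Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the reliability function (the optimal error exponent) of a
discrete memoryless channel is uncomputable. No algorithm approximates it to
within any fixed additive constant, even for additive-noise channels whose
transition probabilities are positive rational numbers. The same holds for the
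optimal tradeoff between rate and minimum distance under a
translation-invariant metric on a finite alphabet. Both results also hold for
linear codes. The proof encodes a tiling problem that stays undecidable when a
small fraction of defects is allowed. It follows that the reliability function
has no computable formula, and that some true upper bounds on it are
unprovable in ZFC (if ZFC is consistent).
\end{abstract}

\section{Introduction}

At rates $R$ below capacity, the error probability of the best block code for
a discrete memoryless channel $W$ decays exponentially in the block length.
The exponent $E_W(R)$ is called the reliability function, and determining it
is one of the oldest problems in information theory
\cite{elias,gallager,sgb}. The random coding and sphere packing bounds agree
above the critical rate. For channels whose zero-error capacity vanishes, the
limit as $R\to0$ is also known \cite{gallager,sgb}. At the rates in between,
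the problem has been open since the 1960s.

For the binary symmetric channel, the upper bounds were improved using linear
programming \cite{mrrw,litsyn}, and Barg and McGregor \cite{barg} showed that
the random coding bound can remain tight somewhat below the critical rate.
Dalai \cite{dalai} obtained upper bounds for general channels, and Dalai and
Polyanskiy \cite{typewriter} improved both the upper and the lower bounds for
typewriter channels. These works leave open whether matching computable bounds
exist for all channels.

At low rates, the reliability function is tied to the largest rate of a code
with a given relative minimum distance. Manin \cite{manin} asked whether this
rate is computable for the Hamming metric. Its extension to general distances
on a finite alphabet is studied in \cite{dalai}.

Several other problems in information theory are known to be undecidable. Li
\cite{li} proved this for conditional affine information inequalities. Network
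coding solvability and conditional independence implication \cite{linc,ky},
and membership in the almost-entropic region \cite{yashfe}, followed. Capacity
is uncomputable for channels with memory \cite{elkouss} (also see
\cite{agarwal,bsp}), as is a one-shot entanglement-assisted zero-error
capacity \cite{bmz}. The closest earlier result is by Boche and Deppe
\cite{bd}, who showed that the reliability function is not a computable
function of a channel whose entries are given as computable reals. Their
obstruction comes from discontinuities at channels with vanishing entries. It
does not apply to a channel given by a table of positive rational numbers.

In this paper, we show that the reliability function is uncomputable for such
channels. More precisely, for every constant $c$, there is no algorithm that
takes a channel $Y=X+Z$ over $\F_2^k$, where the noise $Z$ has a positive
rational probability mass function, together with an integer rate $R$, and
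outputs $E_W(R)$ with error at most $c$ (Theorem~\ref{thm:rel} and
Corollary~\ref{cor:approx}). Hence no formula that an algorithm can evaluate,
single-letter or otherwise, gives the reliability function of every discrete
memoryless channel (see Table~\ref{tab:status}).

We also prove the following:
\begin{itemize}
\item (Rate versus distance) Given a translation-invariant metric on $\F_2^k$
and a rational $\delta$, no algorithm approximates the largest rate of codes
with minimum distance $\delta n$ to within a fixed number of bits.
\item (Linear codes) Both uncomputability results hold if only linear codes
are allowed.
\item (Converse bounds) Every recursively enumerable collection of valid upper
bounds on reliability functions misses bounds that hold with an arbitrarily
large margin. If ZFC is consistent, some such bounds are unprovable in ZFC.
\end{itemize}

Our starting point is the idea of Li \cite{li} that constraints on amounts of
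information can force a finite set to assemble into a tiling. In \cite{li},
the edges and faces of a torus are the blocks of nested partitions, and local
rules are checked through the arithmetic of cardinalities. We place nested
partitions on the \emph{coordinates} of a code, and force them using only its
rate and minimum distance. Since a rate is a limit, we must tolerate a small
fraction of defects. Wang tiles are then unsuitable, because any tiling of the
plane gives tori with few defects. We use tilings built from finite actions of
a free group, whose robust undecidability was proved by Bowen, Chapman,
Lubotzky and Vidick \cite{al1,al2}, building on
$\mathrm{MIP}^*=\mathrm{RE}$ \cite{mipre}. This is the only deep result that
we assume.

Some other ingredients adapt known ideas. Repeating a symbol in coordinates
with complementary distances is the diagonal construction used for the Shannon
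capacity of a graph and its complement \cite{lovasz,alon}. Our hash functions
are two-source extractors \cite{cg}. The sets $D_x(B)$ in
Section~\ref{subsec:pairs} come from density restoration in communication
complexity \cite{glmwz}. Steps 2 and 3 in Section~\ref{subsec:rigid} prove a
simple relative of the theorems in \cite{fkn,and}.

The alphabet in our construction depends on the instance. We do not settle the
following:
\begin{itemize}
\item Computability for a fixed alphabet, including the binary symmetric
channel and Manin's original question.
\item Approximation of the reliability function to within a constant factor.
\item Computability of the zero-error capacity.
\end{itemize}

\begin{table}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
 & $R\to0$ & Below the critical rate & Above the critical rate\\
\hline\hline
Binary symmetric channel & Computable \cite{sgb} & Unknown in general &
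Computable \cite{elias}\\
\hline
Additive or general channels & Computable \cite{sgb} &
Uncomputable (this paper) & Computable \cite{gallager,sgb}\\
\hline
\end{tabular}
\medskip
\caption{\label{tab:status}The reliability function of channels with positive
rational transition probabilities.}
\end{table}

Section~\ref{sec:rel} recalls the definitions, and Section~\ref{sec:tiles}
sets up the tiling problem. Section~\ref{sec:codes} contains the main
construction, which concerns minimum distance. We pass to the reliability
function in Section~\ref{sec:main}, and derive the remaining results in
Section~\ref{sec:related}.

\subsection*{Notations}

Logarithms are binary, and $[n]:=\{1,\ldots,n\}$. Given numbers $s_c$ indexed
by a finite set and a subset $B$, we write $s(B):=\sum_{c\in B}s_c$. Given
vectors $z_c$, we write $z_B:=(z_c)_{c\in B}$. A random subset has
\emph{density} $t$ if it contains each element independently with probability
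$t$. The symmetric difference of sets is denoted by $\triangle$.

\section{Reliability Function\label{sec:rel}}

For a discrete memoryless channel $W$, let $P_e(n,R)$ be the infimum of the
average error probability over codes of length $n$ with at least $2^{nR}$
messages. Let
\[
\underline E_W(R):=\liminf_{n\to\infty}-\frac1n\log P_e(n,R),\qquad
\overline E_W(R):=\limsup_{n\to\infty}-\frac1n\log P_e(n,R).
\]
Either may be taken as the definition of $E_W(R)$, and our results cover both.
An \emph{additive channel} has input $X\in\F_2^k$ and output $X+Z$, where $Z$
is independent of $X$. We call it \emph{positive rational} if every value of
$Z$ has positive rational probability.

A \emph{norm} on $\F_2^k$ is a function $\|\cdot\|$ into the nonnegative
integers that vanishes exactly at $0$ and satisfies the triangle inequality.
The distance between words $x,y\in(\F_2^k)^n$ is $\sum_i\|x_i+y_i\|$. A code
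is \emph{linear} if it is an $\F_2$-subspace.

\section{Tile Systems\label{sec:tiles}}

A \emph{tile system} consists of a set $[K]$ of \emph{kinds} with a partial
order $\preceq$, a \emph{size} $m_\kappa\in\{2,3\}$ for each kind, and a
family of \emph{tiles}. Each tile is a nonempty upward closed set of kinds.

An \emph{arrangement} on a nonempty finite set of \emph{slots} assigns a tile
$T_i$ to each slot $i$ and, for each $\kappa\in T_i$, a set $B_\kappa(i)$ with
\[
i\in B_\kappa(i)\subseteq\{i':\kappa\in T_{i'}\}.
\]
The slot $i$ is \emph{regular} if, for every $\kappa\in T_i$,
\[
|B_\kappa(i)|=m_\kappa,\qquad B_\lambda(i')=B_\lambda(i)\ \text{ for all }
i'\in B_\kappa(i),\ \lambda\succeq\kappa.
\]
This implies $B_\kappa(i)\subseteq B_\lambda(i)$ for $\lambda\succeq\kappa$. A
\emph{tiling} is an arrangement in which all slots are regular. Thus, in a
tiling, the slots whose tiles contain $\kappa$ are partitioned into
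\emph{$\kappa$-blocks} of size $m_\kappa$, and these partitions are nested
according to $\preceq$.

We use the following result.

\begin{thm}[\cite{al1,al2}]\label{thm:al}
There is an algorithm that maps a Turing machine $M$ to a finitely generated
free group $\mathbf F$, a finite set $\Omega\subseteq\mathbf F$, and a family
$\mathcal A$ of subsets of $\Omega$, with the following property. Call a point
$x$ of an $\mathbf F$-set \emph{accepted} if
$\{v\in\Omega:vx=x\}\in\mathcal A$. If $M$ halts, there is a nonempty finite
$\mathbf F$-set whose points are all accepted. Otherwise, there is
$\epsilon>0$ such that in every nonempty finite $\mathbf F$-set, at least a
fraction $\epsilon$ of the points are not accepted.
\end{thm}

This is \cite[Theorem 1.1]{al2} combined with the translation of tailored
games into subgroup tests, which is the second main theorem of \cite{al1}. A
subgroup test is a distribution over finitely many conditions of the above
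form. We accept a point if it satisfies all conditions of positive
probability.

\begin{lem}\label{lem:tiles}
There is an algorithm that maps a Turing machine $M$ to a tile system with the
following property. If $M$ halts, the system has a tiling. Otherwise, there is
$\epsilon'>0$ such that every arrangement on $n$ slots has at least
$\epsilon'n$ irregular slots.
\end{lem}

\begin{IEEEproof}
Apply Theorem~\ref{thm:al}. By enlarging $\Omega$ and adjusting $\mathcal A$,
assume that $\Omega$ is a ball of positive radius around the identity $1$. We
use the following kinds, and the order generated by the stated relations.
\begin{itemize}
\item Edges $\mathsf E^{01}_v,\mathsf E^{12}_v,\mathsf E^{02}_v$ for
$v\in\Omega$, of size $2$.
\item Triangles $\mathsf T_{u,v}$ for $u,v,uv\in\Omega$, of size $3$, above
$\mathsf E^{01}_v$, $\mathsf E^{12}_u$ and $\mathsf E^{02}_{uv}$.
\item Colors $\mathsf C_{v,a}$ for $v\in\Omega$, $a\in[|\Omega|]$, of size
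$2$, below $\mathsf E^{01}_v$.
\item Equalities $\mathsf Q_v$ for $v\in\Omega$, of size $2$, below
$\mathsf E^{01}_v$ and $\mathsf E^{01}_1$.
\end{itemize}
Each tile has a \emph{layer} $l\in\{0,1,2\}$. It contains all triangles, and
exactly those edges whose superscript contains $l$. Its other kinds are as
follows.
\begin{itemize}
\item Layer $0$ has a tile for each $\gamma:\Omega\to[|\Omega|]$ such that
$\Omega':=\{v:\gamma(v)=\gamma(1)\}\in\mathcal A$. It contains
$\mathsf C_{v,\gamma(v)}$ for $v\in\Omega$ and $\mathsf Q_v$ for
$v\in\Omega'$.
\item Layer $1$ has a tile for each $a\in[|\Omega|]$ (its color) and each
$\Omega'\subseteq\Omega$. It contains $\mathsf C_{v,a}$ for $v\in\Omega$ and
$\mathsf Q_v$ for $v\in\Omega'$.
\item Layer $2$ has one tile, with no other kinds.
\end{itemize}

Suppose that all points of a finite $\mathbf F$-set $\mathcal X$ are accepted.
Greedily choose $a:\mathcal X\to[|\Omega|]$ with $a(vx)\ne a(x)$ whenever
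$v\in\Omega$ and $vx\ne x$. Take the slots $\mathcal X\times\{0,1,2\}$, with
the second coordinate as the layer. Give $(x,0)$ the tile with
$\gamma(v)=a(vx)$, and $(x,1)$ the tile with color $a(x)$ and
$\Omega'=\{v:vx=x\}$. The blocks of $\mathsf E_v^{ll'}$ are
$\{(x,l),(vx,l')\}$, and those of $\mathsf T_{u,v}$ are
$\{(x,0),(vx,1),(uvx,2)\}$. The blocks of $\mathsf C_{v,a}$ and $\mathsf Q_v$
are those $\mathsf E_v^{01}$-blocks whose slots contain that kind. This is a
tiling.

Conversely, suppose that $M$ does not halt, and consider an arrangement on $n$
slots of which $d$ are irregular. Implied constants depend only on the tile
system. Call $i$ \emph{good} if all members of all sets $B_\kappa(i)$ are
regular. If $i$ is regular and $i'\in B_\kappa(i)$, then $B_\kappa(i')$
contains $i$ and has size at most $3$. Hence only $O(d)$ slots are not good.

Let $i$ be good, and let $\mathsf T$ be a triangle. For each edge
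$\mathsf E\prec\mathsf T$, the sets $B_{\mathsf E}(\cdot)$ pair off the slots
of $B_{\mathsf T}(i)$ that contain $\mathsf E$, so there are at most two such
slots. Each of the three slots contains two of the three edges below
$\mathsf T$. Hence each edge is missed by exactly one slot, and
$B_{\mathsf T}(i)$ has one slot in each layer.

Every edge lies below a triangle. Therefore, for $\mathsf E=\mathsf E_v^{ll'}$,
the pairs $B_{\mathsf E}(i)$ with $i$ good form a matching between layers $l$
and $l'$ that misses $O(d)$ slots. Discard $O(d)$ slots so that the layers
have equal size, and extend what remains of each matching to a bijection
$\pi_v^{ll'}$. Write $\equiv$ for agreement outside $O(d)$ points. The
triangles give
\[
\pi_u^{12}\pi_v^{01}\equiv\pi_{uv}^{02}\equiv\pi_1^{12}\pi_{uv}^{01}.
\]
Taking $v=1$ gives $\pi_u^{12}\equiv\pi_1^{12}\pi_u^{01}(\pi_1^{01})^{-1}$.
Hence the permutations $\sigma_v:=(\pi_1^{01})^{-1}\pi_v^{01}$ of layer $0$
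satisfy $\sigma_u\sigma_v\equiv\sigma_{uv}$ for $u,v,uv\in\Omega$. Let each
free generator $u$ act by $\sigma_u$. By induction on length, each
$v\in\Omega$ acts as $\sigma_v$ outside $O(d)$ points.

Let $x$ be a good slot of layer $0$ none of whose partners was discarded, and
let its tile be given by $\gamma$ and $\Omega'$. The kind
$\mathsf C_{v,\gamma(v)}$ shows that $\pi_v^{01}x$ has color $\gamma(v)$, so
$\sigma_vx\ne x$ for $v\notin\Omega'$. The kind $\mathsf Q_v$ shows that
$\sigma_vx=x$ for $v\in\Omega'$. Thus all but $O(d)$ points are accepted.
Theorem~\ref{thm:al} gives $\epsilon(n/3-O(d))\le O(d)$, which proves the
claim.
\end{IEEEproof}

\section{Construction of Codes and Tilings\label{sec:codes}}

The following theorem on minimum distance is the core of the paper.

\begin{thm}\label{thm:dist}
There is an algorithm that, given a Turing machine $M$ and an integer
$j\ge3$, outputs positive integers $k,R,\Gamma$ and a norm on $\F_2^k$ such
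that:
\begin{enumerate}
\item If $M$ halts, there is $n_0$ such that, for every $j$ and every multiple
$n$ of $n_0$, some linear code of length $n$ has at least $2^{(R+1)n}$ words
and minimum distance at least $(3\Gamma+1)n$.
\item If $M$ does not halt, then for all sufficiently large $j$ we have
$R>j+1$, and every code of any length $n$ with at least $2^{(R-j-1)n}$ words
has minimum distance at most $(3\Gamma+1/2)n$.
\end{enumerate}
\end{thm}

We prove it in the five subsections below. Fix the tile system that
Lemma~\ref{lem:tiles} assigns to $M$. Constants implied by $O(\cdot)$ depend
only on this system. In particular, they do not depend on $j$, on the length,
or on the parameter $p$ introduced later.

\subsection{Construction of the Norm}

Let $\beta:=3K+1$, and define
\[
s_\kappa:=\beta^{K+1}+\beta^\kappa,\qquad
\bar s_\kappa:=m_\kappa s_\kappa,\qquad
w_\kappa:=\sum_{\lambda\succeq\kappa}\bar s_\lambda,\qquad
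S:=\sum_\kappa s_\kappa.
\]
These weights let us recognize kinds from amounts of information. For
nonnegative integers $n_\lambda$,
\begin{equation}
\sum_\lambda n_\lambda s_\lambda=w_\kappa\quad\Rightarrow\quad
n_\lambda=m_\lambda\mathbf 1\{\lambda\succeq\kappa\}\ \text{ for all }\lambda.
\label{eq:digits}
\end{equation}
Indeed, $w_\kappa<\beta^{K+2}$ gives $\sum_\lambda n_\lambda<\beta$, and we
can compare digits in base $\beta$.

Let $b:=j^2$. An \emph{atom} of kind $\kappa$ is a vector of $\bar s_\kappa b$
bits. A \emph{content} of kind $\kappa$ is a tuple of atoms, one of each kind
$\lambda\succeq\kappa$, and so has $w_\kappa b$ bits. We choose functions
$h_\kappa$ from contents of kind $\kappa$ to $[m_\kappa]$, and say that a
content $z$ \emph{hits} $\rho$ if $z\ne0$ and $h_\kappa(z)=\rho$.

\begin{lem}\label{lem:hash}
One can compute functions $h_\kappa$ from the tile system and $j$ such that
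the following holds for all large $j$. Let $J$ be a nonempty set of kinds, and
let $\rho_\kappa\in[m_\kappa]$. Let $(Z_\kappa)_{\kappa\in J}$ and
$(Z'_\kappa)_{\kappa\in J}$ be two independent random tuples of contents, in
which each entry takes each value with probability at most $2^{-j}$. Then
\[
\Pb\big(Z_\kappa+Z'_\kappa\text{ hits }\rho_\kappa\text{ for all }
\kappa\in J\big)\ge\prod_{\kappa\in J}m_\kappa^{-1}-\frac2j.
\]
\end{lem}

\begin{IEEEproof}
Let $q:=j^5$. Call two lists of $q$ tuples \emph{generic} if, in each entry
$\kappa\in J$, the $q^2$ sums of a tuple from the first list and a tuple from
the second are distinct and nonzero. We require that, for all $J$, $\rho$ and
generic lists, a fraction at least $\prod_{\kappa\in J}m_\kappa^{-1}-1/j$ of
these sums hit $\rho$ in every entry.

For uniformly random functions $h_\kappa$, Hoeffding's inequality shows that
one such requirement fails with probability at most $\exp(-2j^8)$. There are
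$2^{O(bq)}=2^{O(j^7)}$ requirements, so suitable functions exist for large
$j$. We find them by exhaustive search, and use constant functions if there
are none.

Now form the lists from $q$ independent copies of each random tuple. They fail
to be generic with probability at most $2Kq^42^{-j}\le1/j$. Taking the
expectation of the fraction proves the claim.
\end{IEEEproof}

A \emph{label} $\ell$ consists of a tile $T$ and a \emph{role}
$\rho_\kappa\in[m_\kappa]$ for each $\kappa\in T$. Let
\[
\Phi:=4Sb^2,\qquad\Gamma:=2\Phi^2,\qquad R:=Sb-3S-2.
\]
Let $\mathbb G_\ell$ be the vector space whose elements consist of
\begin{itemize}
\item an atom $a_\kappa$ for each $\kappa\in T$,
\item a \emph{filler} of $(S-s(T))b$ bits, and
\item a \emph{tag} of $3\Gamma(Sb+2)$ bits.
\end{itemize}
The atoms and the filler form the \emph{core}, which has at most $3Sb$ bits.
For $v\in\mathbb G_\ell$ and $\kappa\in T$, let
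$z_\kappa(v):=(a_\lambda)_{\lambda\succeq\kappa}$, and define
\[
\chi_\kappa(v):=\begin{cases}
0 & \text{if }z_\kappa(v)=0,\\
1-m_\kappa & \text{if }z_\kappa(v)\text{ hits }\rho_\kappa,\\
1 & \text{otherwise,}
\end{cases}
\]
\[
\phi(v):=b^2\sum_{\kappa\in T}s_\kappa\chi_\kappa(v)
+2b\cdot\mathbf 1\{\text{the core of }v\text{ is nonzero}\}.
\]
Then $|\phi|\le\Phi$, and $\phi(v)=0$ if the core of $v$ is zero.

The alphabet is $\F_2^k:=\bigoplus_\ell\mathbb G_\ell$. Call a letter
\emph{pure} if it is a nonzero element of a single $\mathbb G_\ell$. Define
\[
\|v\|:=\begin{cases}
0 & \text{if }v=0,\\
3\Gamma+\phi(v) & \text{if }v\text{ is pure},\\
2\Gamma & \text{otherwise.}
\end{cases}
\]
All nonzero values lie in $[2\Gamma,4\Gamma]$, so this is a norm.

\subsection{Construction of a Code from a Tiling}

We prove part 1. If $M$ halts, there is a tiling on some number $n_0$ of
slots. Disjoint copies give a tiling on any multiple $n$ of $n_0$. Assign the
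roles $1,\ldots,m_\kappa$ to the slots of each $\kappa$-block, so that every
slot $i$ has a label $\ell_i$. Our code is a subspace of
$\prod_i\mathbb G_{\ell_i}$.

Choose an atom for each block, write it in all slots of that block, and choose
the fillers freely. The resulting sequences of cores form a space of dimension
$Sbn$. Since blocks are nested, all slots of a $\kappa$-block have the same
content $z_\kappa$. If it is nonzero, it hits exactly one of their roles.
Hence $\chi_\kappa$ sums to zero over each $\kappa$-block.

At most $2^{(3S+1)n}$ sequences have fewer than $n/b$ nonzero cores. Take a
maximal subspace containing no such sequence other than $0$. Its translates by
these sequences cover the whole space, so its dimension is at least
$(Sb-3S-1)n=(R+1)n$.

Attach tags by a uniformly random linear map on this subspace. A fixed nonzero
word has more than $n/(3\Gamma)$ zero tags with probability at most
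$2^n2^{-(Sb+2)n}$. By the union bound, we can fix a map for which no nonzero
word does. Every nonzero codeword $x$ then satisfies
\[
\sum_i\|x_i\|=3\Gamma|\{i:x_i\ne0\}|+\sum_i\phi(x_i)
\ge(3\Gamma n-n)+2n,
\]
as required.

\subsection{Construction of Close Pairs\label{subsec:pairs}}

We turn to part 2. Let $j$ be large. Suppose that a code of length $n_1$ has
at least $2^{(R-j-1)n_1}$ words and minimum distance greater than
$(3\Gamma+1/2)n_1$. Translate it so that it contains $0$. Comparing with $0$
shows that every other word has at most $\Phi n_1/\Gamma=n_1/(2\Phi)$ letters
that are not pure.

By the pigeonhole principle, pass to a subcode $\mathcal C$ whose words have
the same set $I$ of pure coordinates, and the same labels and fillers on $I$.
We regard $I$ as a set of $n\ge n_1/2$ slots with tiles $T_i$. A \emph{cell}
is a pair $c=(i,\kappa)$ with $\kappa\in T_i$. Let $V$ be the set of cells, so
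$n\le|V|\le Kn$. A cell inherits $m_c,s_c,\bar s_c,w_c$ from its kind and a
role from the label of its slot. Write $z_c(x):=z_\kappa(x_i)$ and
$\chi_c(x):=\chi_\kappa(x_i)$. Let
$c\up:=\{(i,\lambda):\lambda\succeq\kappa\}$ and
$B\up:=\bigcup_{c\in B}c\up$. Note that $z_B$ determines $z_{B\up}$.

There are $2^{O(n)}$ choices of $I$ and the labels, and $2^{b(Sn-s(V))}$
choices of the fillers. Hence we can ensure
\begin{equation}
\log|\mathcal C|\ge b\,s(V)-O(jn).\label{eq:size}
\end{equation}
Each coordinate outside $I$ contributes at most $3\Gamma+\Phi$ to a distance,
so distinct $x,y\in\mathcal C$ satisfy $\sum_{i\in I}\phi(x_i+y_i)>0$.
Therefore
\begin{equation}
z_V(x)\ne z_V(y)\quad\text{and}\quad
\sum_{c\in V}s_c\chi_c(x+y)\ge-\frac{2n}{b}.\label{eq:nopair}
\end{equation}

The plan is to build two codewords cell by cell, making $\chi_c(x+y)$ negative
on chosen cells. Cells that are still undetermined afterwards contribute
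almost nothing on average. Hence \eqref{eq:nopair} can hold only if the chosen
cells determine many other cells.

Let $X$ be uniform on $\mathcal C$. For $x\in\mathcal C$ and $B,B'\subseteq V$,
define
\[
\iota_x(B):=-\log\Pb(z_B(X)=z_B(x)),\qquad
\iota_x(B'|B):=\iota_x(B\cup B')-\iota_x(B).
\]
We use two notions of the cells determined by $B$. The first is
\[
H_x(B):=\{e\in V:\iota_x(\{e\}|B)\le3j\}\supseteq B\up.
\]
Given $z_B(x)$, at most $2^{3j}$ values of $z_e(x)$ make $e\in H_x(B)$. The
second is the set $D_x(B)$ that minimizes $\iota_x(D)-3j|D|$ over
$D\supseteq B\up$, with ties broken by a fixed rule. By minimality,
\begin{equation}
\iota_x(D_x(B))\le\iota_x(B)+3j|V|,\qquad
\iota_x(J|D_x(B))\ge3j|J|\ \text{ for }J\subseteq V\setminus D_x(B).
\label{eq:dense}
\end{equation}

Fix a linear order on $V$, and write $A_{<c}:=\{c'\in A:c'<c\}$. For
$U,A\subseteq V$, define
\[
J_x(c):=c\up\setminus H_x(U\cup A_{<c})\ \ (c\in A),\qquad
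F_x(U,A):=\bigcup_{c\in A}J_x(c).
\]
The sets $J_x(c)$ are disjoint subsets of $D_x(U\cup A)\setminus U$. The
\emph{$(U,A)$-class} of $x$ consists of the codewords that have the same sets
$J_x(c)$, $c\in A$, and the same set $D_x(U\cup A)$. Finally, let
\[
Y_x(A):=\bigcup_{c\in V}\big(c\up\cap H_x(A_{<c})\big).
\]

\begin{lem}\label{lem:typical}
There is $x\in\mathcal C$ all of whose classes have probability at least
$2^{-O(n)}$, and for which $r:=\iota_x/b$ satisfies, for all
$A,B,U\subseteq V$,
\begin{align}
r(A\cup B)+r(A\cap B)&\le r(A)+r(B)+O(n/j),\label{eq:t1}\\
r(A)&\le w(A)+O(n/j),\label{eq:t2}\\
r(V)&\le r(U)+\bar s(F_x(U,V))+O(n/j),\label{eq:t3}\\
r(A\cup Y_x(A))&\le r(A)+O(n/j).\label{eq:t4}
\end{align}
\end{lem}

\begin{IEEEproof}
We list $2^{O(n)}$ bad events, each of probability at most $2^{-\tau}$. If
$\tau$ is a large enough constant multiple of $n$, some $x$ avoids all of
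them.

First, we exclude every class of probability at most $2^{-\tau}$. Next,
summing over the values of $z_{A\cup B}$ gives
\[
\Ex\,2^{\iota_X(A\cup B)+\iota_X(A\cap B)-\iota_X(A)-\iota_X(B)}\le1.
\]
We exclude the event that the exponent exceeds $\tau$, which gives
\eqref{eq:t1}.

Finally, let $G\subseteq\mathcal C$ and $B,B'\subseteq V$ be such that, for
each value of $z_B$, the tuple $z_{B'}$ takes at most $L$ values on $G$. Then
\[
\Pb\big(X\in G,\ \iota_X(B'|B)>\log L+\tau\big)\le2^{-\tau}.
\]
We exclude this event in three cases.
\begin{itemize}
\item For \eqref{eq:t2}, take $G=\mathcal C$, $B=\emptyset$, $B'=A$ and
$\log L=b\,w(A)$.
\item For \eqref{eq:t3}, let $G$ be a $(U,V)$-class, $B=U$ and $B'=V$. Go
through the cells $c$ in order. To specify $z_c$, give the atoms of the cells
in $J_x(c)$, and one of at most $2^{3j}$ contents for each other cell of
$c\up$. Thus we can take $\log L=b\,\bar s(F_x(U,V))+3jK|V|$.
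\item For \eqref{eq:t4}, take $B=A$, any $B'$, and $G=\{x:Y_x(A)=B'\}$. Each
cell lies in at most $K$ sets $c\up$, so we can take $L=(K2^{3j})^{|V|}$.
\end{itemize}
Dividing by $b=j^2$ gives the stated errors.
\end{IEEEproof}

Fix this $x$, and drop it from the notation.

\begin{lem}\label{lem:pair}
For all $U,A\subseteq V$,
\[
\bar s(F(U,A))\le s\big(D(U\cup A)\setminus U\big)+O(n/j).
\]
\end{lem}

\begin{IEEEproof}
Let $G$ be the $(U,A)$-class of $x$, and write $F:=F(U,A)$, $D:=D(U\cup A)$.
We maintain two partial assignments of contents to cells. The \emph{mass} of a
partial assignment is the conditional probability of $X\in G$ given that
assignment. Both start from the same value of $z_U$, chosen with mass at least
$\Pb(X\in G)\ge2^{-O(n)}$.

Process the cells $c\in A$ in order, extending each assignment by a value of
$z_c$. By averaging, some extension does not decrease the mass. We use such
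extensions if $J(c)=\emptyset$. Otherwise there are two cases.

If one assignment has an extension that multiplies its mass by at least $2^j$,
use it, and extend the other assignment without decreasing its mass. Call this
step a \emph{jump}.

If not, consider for each assignment the extensions that keep at least half of
its mass. Their total conditional probability is at least $2^{-j-1}$. Draw one
of them according to the conditional law of $z_c(X)$, independently for the
two assignments. Each such extension is consistent with a word of $G$. By the
definition of $J(c)$, for $e\in J(c)$, each value of $z_e$ is therefore drawn
with probability at most $2^{-3j}2^{j+1}\le2^{-j}$. The cells of $J(c)$ have
distinct kinds, and $3^{-K}>2/j$. By Lemma~\ref{lem:hash}, we can choose the
two extensions so that, for every $e\in J(c)$, the sum of the two contents of
$e$ hits the role of $e$. Call these cells \emph{forced}.

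Each step multiplies a mass by at least $1/2$, and masses never exceed $1$.
Hence there are $O(n/j)$ jumps, and all but $O(n/j)$ cells of $F$ are forced.
If no cell is forced, the lemma follows, so assume that some cell is forced.

Extend both assignments to $D$ without decreasing their masses, which are
still at least $2^{-O(n)}$. Let $G_1,G_2$ be the sets of words of $G$
consistent with them. As long as a cell outside $D$ that has not yet been
fixed has the same content on more than a fraction $2^{-j}$ of $G_1$, fix that
content and restrict $G_1$ accordingly. Let $J_1$ be the set of cells fixed in
this way. For a word $y$ in the final set $G_1$, \eqref{eq:dense} gives
\[
2^{-O(n)}2^{-j|J_1|}\le2^{-\iota_y(J_1|D)}\le2^{-3j|J_1|}.
\]
Thus $|J_1|=O(n/j)$. Do the same for $G_2$, obtaining $J_2$.

Draw $X_1,X_2$ independently and uniformly from $G_1,G_2$. They are distinct,
since they differ on a forced cell. The value $\chi_e(X_1+X_2)$ is $0$ for
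$e\in U$, is $1-m_e$ for forced $e$, and is always at most $1$. For
$e\notin D\cup J_1\cup J_2$, Lemma~\ref{lem:hash} shows that its expectation
is at most $1-m_e(1/m_e-2/j)\le6/j$. Hence
\[
\Ex\sum_{e\in V}s_e\chi_e(X_1+X_2)\le s(D\setminus U)-\bar s(F)+O(n/j).
\]
Comparing with \eqref{eq:nopair} proves the lemma.
\end{IEEEproof}

Let $0<p\le1/10$ and $u:=2p-p^2$, and assume $j\ge p^{-2}$. The function $r$
is monotone, $r(\emptyset)=0$, and $D(A)\supseteq A\up$. We claim that, for
some $\xi=O(p^2n)$ and all $A,B\subseteq V$,
\begin{gather}
r(A\cup B)+r(A\cap B)\le r(A)+r(B)+\xi,\label{eq:r1}\\
s(A)-\xi\le r(A)\le w(A)+\xi,\label{eq:r2}\\
r(D(A))\le r(A)+\xi,\label{eq:r3}
\end{gather}
and that a random set $A$ of density $t\in\{p,u\}$ satisfies
\begin{equation}
\Ex\,s(D(A))\ge t\,w(V)-\xi.\label{eq:r4}
\end{equation}

The bounds \eqref{eq:r1}, \eqref{eq:r3} and the upper bound in \eqref{eq:r2}
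follow from \eqref{eq:t1}, \eqref{eq:dense} and \eqref{eq:t2}. By
\eqref{eq:t3} and Lemma~\ref{lem:pair},
$r(V)-r(U)\le s(V\setminus U)+O(n/j)$. By \eqref{eq:size} and
\eqref{eq:nopair}, $r(V)=b^{-1}\log|\mathcal C|\ge s(V)-O(n/j)$. This gives
the lower bound in \eqref{eq:r2}.

For \eqref{eq:r4}, the event $c\in A$ is independent of $A_{<c}$, so
\[
\Ex\,\bar s(F(\emptyset,A))
=t\sum_{c\in V}\Ex\,\bar s\big(c\up\setminus H(A_{<c})\big)
\ge t\,w(V)-3Kt\,\Ex\,s(Y(A)).
\]
By \eqref{eq:t4} and \eqref{eq:r2}, $\Ex\,s(Y(A))=O(pn)$.
Lemma~\ref{lem:pair} with $U=\emptyset$ now gives \eqref{eq:r4}.

\subsection{Construction of an Arrangement\label{subsec:rigid}}

By \eqref{eq:r2} and \eqref{eq:r3}, the bound \eqref{eq:r4} says that a sparse
random set determines nearly as many cells as its information allows. We show
that this forces the cells to group into nested blocks.

\begin{lem}\label{lem:rigid}
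Under \eqref{eq:r1}--\eqref{eq:r4}, there is an arrangement on $I$ with
$O(p^{1/4}n)$ irregular slots.
\end{lem}

\begin{IEEEproof}
For real random variables, write $P\lesssim Q$ if
$\Ex P\le\Ex Q+O(p^2n)$, and $P\approx Q$ if this holds in both directions.
For random sets, write $A\vdash B$ if $r(A\cup B)\lesssim r(A)$. By
\eqref{eq:r1} and monotonicity,
\[
r(A'\cup B)-r(A')\le r(A\cup B)-r(A)+\xi\qquad\text{for }A\subseteq A'.
\]
Hence $\vdash$ is transitive, and is preserved by taking a subset or a union
of two sets on the right. By \eqref{eq:r2}, $A\vdash B$ whenever
$|B|\approx0$. Each argument below uses these rules a bounded number of times.

If $A$ has density $p$ or $u$, then \eqref{eq:r2}--\eqref{eq:r4} give
\begin{equation}
w(A)\approx s(D(A))\approx r(D(A))\approx r(A).\label{eq:tight}
\end{equation}
In particular $A\vdash D(A)$. For such $A$, we also have
\begin{equation}
A\vdash B\quad\Rightarrow\quad|B\setminus D(A)|\approx0,\label{eq:max}
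\end{equation}
because $s(B\cup D(A))\lesssim r(B\cup D(A))\lesssim r(A)\approx s(D(A))$.

\smallskip
\emph{Step 1: $D$ nearly preserves unions.} Let $A_1,A_2$ be independent of
density $p$. From now on $A:=A_1\cup A_2$, which has density $u$. Write
$D_l:=D(A_l)$. Since $A\subseteq D_1\cup D_2$,
\[
s(D_1\cap D_2)\lesssim r(D_1\cap D_2)\lesssim r(D_1)+r(D_2)-r(A)
\approx(2p-u)w(V)\approx0.
\]
Hence $s(D_1\cup D_2)\approx s(D(A))$. Also $A\vdash D_1\cup D_2$, so
\eqref{eq:max} gives $|D(A)\triangle(D_1\cup D_2)|\approx0$.

Let $f_e(B):=\mathbf 1\{e\in D(B)\}$ and $\mu_e:=\Ex f_e(A)$. We obtain
\begin{equation}
\sum_e\Ex\big(f_e(A)-f_e(A_1)-f_e(A_2)\big)^2=O(p^2n),\qquad
\sum_e\mu_e^2=O(p^2n).\label{eq:add}
\end{equation}
The second bound follows from
$\mu_e\le2\Pb(e\in D_1)+\Pb(e\in D(A)\setminus(D_1\cup D_2))$ and
$\sum_e\Pb(e\in D_1)^2=\Ex|D_1\cap D_2|$.

\smallskip
\emph{Step 2: the functions $f_e$ are nearly affine.} Expand
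$f_e(A)=\sum_{Q\subseteq V}\hat f_e(Q)\psi_Q(A)$ in the orthonormal basis
\[
\psi_Q(A):=\prod_{c\in Q}\frac{\mathbf 1\{c\in A\}-u}{\sqrt{u(1-u)}},
\]
and let $\eta_e:=\sum_{|Q|\ge2}\hat f_e(Q)^2$. The function
$\Ex[\psi_Q(A)|A_1]$ is $\alpha^{|Q|}$ times the corresponding basis function
for density $p$, where $\alpha^2=(1-p)/(2-p)<1/2$. The least mean square error
in approximating $f_e(A)$ by a function of $A_1$ plus a function of $A_2$ is
therefore
\[
\Var f_e(A)-2\Var\,\Ex[f_e(A)|A_1]
=\sum_{Q\ne\emptyset}(1-2\alpha^{2|Q|})\hat f_e(Q)^2\ge\eta_e/2.
\]
By \eqref{eq:add}, $\sum_e\eta_e=O(p^2n)$.

\smallskip
\emph{Step 3: rounding the coefficients.} Suppose that $\mu_e\le1/100$. The
affine part of $f_e$ is
\[
L_e=\mu_e+\sum_ca_{ce}(\mathbf 1\{c\in A\}-u),\qquad
a_{ce}=\Ex[f_e(A)|c\in A]-\Ex[f_e(A)|c\notin A]\in(-1/2,1].
\]
Let $N(e):=\{c:a_{ce}>1/2\}$. Then
$\delta_{ce}:=|a_{ce}-\mathbf 1\{c\in N(e)\}|$ is the distance from $a_{ce}$
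to the nearest integer. Since $u(1-u)\sum_ca_{ce}^2\le\mu_e$, we have
$u|N(e)|\le5\mu_e$.

The function $f_e$ is integer valued, and
$\Ex(L_e-f_e(A))^2=\eta_e\le1/100$. Hence
\begin{align*}
1-2\pi^2\eta_e\le\big|\Ex\exp(2\pi\sqrt{-1}\,L_e)\big|
&=\prod_c\big(1-4u(1-u)\sin^2(\pi a_{ce})\big)^{1/2}\\
&\le\exp\Big(-8u(1-u)\sum_c\delta_{ce}^2\Big),
\end{align*}
which gives $u(1-u)\sum_c\delta_{ce}^2\le5\eta_e$. Thus
$g_e:=f_e(A)-|A\cap N(e)|$ has variance at most $6\eta_e$. Moreover
$\Pb(g_e\ne0)\le6\mu_e\le0.06$, so $(\Ex g_e)^2\le0.06\,\Ex g_e^2$ by the
Cauchy--Schwarz inequality. It follows that $\Ex g_e^2\le7\eta_e$.

If $\mu_e>1/100$, put $N(e):=\emptyset$ and define $g_e$ in the same way. Then
$\Ex g_e^2=\mu_e\le100\mu_e^2$. Since each $g_e$ is an integer, we conclude
that
\begin{equation}
\sum_e\Ex|g_e|=O(p^2n),\qquad\sum_e|N(e)|^2=O(n),\qquad u|N(e)|\le1/20.
\label{eq:N}
\end{equation}
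Define $\cl(c):=\{e:c\in N(e)\}$ and $\cl(B):=\bigcup_{c\in B}\cl(c)$. By
\eqref{eq:N},
\begin{equation}
|D(A)\triangle\cl(A)|\approx0,\qquad
u\sum_cs(\cl(c))\approx s(D(A))\approx u\,w(V).\label{eq:cl}
\end{equation}

\smallskip
\emph{Step 4: the weight of $\cl(c)$.} Fix any $U\subseteq V$. Let $A'$ agree
with $A$ on $U$ and be an independent copy of $A$ outside $U$. Let
$D_*:=D(A)\cap D(A')$, which contains $A\cap U$. The expected size of
$\cl(A\setminus U)\cap\cl(A'\setminus U)$ is at most $u^2\sum_e|N(e)|^2$.
Hence \eqref{eq:N} and \eqref{eq:cl} give
$|D_*\triangle\cl(A\cap U)|\approx0$.

By \eqref{eq:r1}, \eqref{eq:r2} and \eqref{eq:tight},
\[
r(D_*)\lesssim s(D(A))+s(D(A'))-s(D(A)\cup D(A'))=s(D_*),
\]
and $w(A)\approx r(A)\lesssim r(A\cap U)+w(A\setminus U)$. Therefore
\begin{equation}
u\,w(U)\lesssim r(A\cap U)\le r(D_*)\lesssim s(D_*)
\lesssim u\sum_{c\in U}s(\cl(c)).\label{eq:chain}
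\end{equation}
Take $U=\{c:s(\cl(c))<w_c\}$ and combine with \eqref{eq:cl} to get
\begin{equation}
\sum_c|s(\cl(c))-w_c|=O(pn).\label{eq:full}
\end{equation}
Consequently, for every $U$, the two ends of \eqref{eq:chain} differ by
$O(p^2n)$. Thus $r(D_*)\approx r(A\cap U)$, and, uniformly in $U$,
\begin{equation}
A\cap U\vdash\cl(A\cap U).\label{eq:local}
\end{equation}

\smallskip
\emph{Step 5: transitivity.} Consider fixed sets $P(c)\subseteq V$ with
$\sum_e|\{c:e\in P(c)\}|^2=O(n)$, and write $P(A):=\bigcup_{c\in A}P(c)$. We
claim that
\begin{equation}
A\vdash P(A)\quad\Rightarrow\quad\sum_c|P(c)\setminus\cl(c)|=O(pn).
\label{eq:absorb}
\end{equation}
Let $k_e$ be the number of $c\notin N(e)$ with $e\in P(c)$. Then
\[
\Pb\big(e\in P(A)\setminus\cl(A)\big)
=(1-u)^{|N(e)|}\big(1-(1-u)^{k_e}\big)\ge\tfrac12(uk_e-u^2k_e^2).
\]
The left sides sum to $O(p^2n)$ by \eqref{eq:max} and \eqref{eq:cl}. This
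proves \eqref{eq:absorb}.

Taking $P(c)=c\up$ shows that $c\up\subseteq\cl(c)$ for all but $O(pn)$ cells.
Next, let $\sigma:U\to V$ be an injection with $\sigma(c)\in\cl(c)$. We have
$A\vdash\cl(A)\supseteq\sigma(A\cap U)$. The set $\sigma(A\cap U)$ has the
same distribution as $A\cap\sigma(U)$, so \eqref{eq:local} gives
$A\vdash\cl(\sigma(A\cap U))$. Apply \eqref{eq:absorb} with
$P(c)=\cl(\sigma(c))$ for $c\in U$ and $P(c)=\emptyset$ otherwise. It shows
that $\cl(\sigma(c))\subseteq\cl(c)$ for all but $O(pn)$ cells $c\in U$.

Call $c$ \emph{full} if $s(\cl(c))=w_c$. By \eqref{eq:full}, all but $O(pn)$
cells are full. By \eqref{eq:digits}, if $c$ is full and has kind $\kappa$,
then $\cl(c)$ consists of exactly $m_\lambda$ cells of each kind
$\lambda\succeq\kappa$.

Consider the bipartite graph of pairs $(c,e)$ with $c$ full and $e\in\cl(c)$.
By \eqref{eq:N}, only $O(p^{1/2}n)$ pairs have $|N(e)|>p^{-1/2}$. The
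remaining graph has maximum degree $O(p^{-1/2})$, and hence is a union of
$O(p^{-1/2})$ matchings. Apply the bound for $\sigma$ to each matching. We
find that all but $O(p^{1/2}n)$ cells $c$ are \emph{sound}, meaning that
\[
c\text{ is full},\qquad c\up\subseteq\cl(c),\qquad
\cl(e)\subseteq\cl(c)\ \text{ for all }e\in\cl(c).
\]

\smallskip
\emph{Step 6: the arrangement.} Define
\[
B_\kappa(i):=\{i\}\cup\{i':(i',\kappa)\in\cl(i,\kappa)\}.
\]
Let $V'$ be the set of cells whose slot contains an unsound cell, so
$|V'|=O(p^{1/2}n)$. By \eqref{eq:N} and the Cauchy--Schwarz inequality, the
number of cells $c$ for which $\cl(c)$ meets $V'$ is at most
$\sum_{e\in V'}|N(e)|=O(p^{1/4}n)$.

Let $i$ be a slot that contains no such cell and no cell of $V'$. We show that
$i$ is regular. Each cell $c=(i,\kappa)$ is sound, so
$|B_\kappa(i)|=m_\kappa$. Let $i'\in B_\kappa(i)$ and $\lambda\succeq\kappa$.
All cells of $i'$ are sound. Hence
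$(i',\lambda)\in\cl(i',\kappa)\subseteq\cl(c)$, and so
$\cl(i',\lambda)\subseteq\cl(c)$. Both of these last sets contain exactly
$m_\lambda$ cells of kind $\lambda$. Therefore $B_\lambda(i')$ is the set of
slots of the cells of kind $\lambda$ in $\cl(c)$. This set does not depend on
$i'$, so it equals $B_\lambda(i)$.
\end{IEEEproof}

\subsection{Reduction from the Tiling Problem}

Suppose that $M$ does not halt, and let $\epsilon'$ be given by
Lemma~\ref{lem:tiles}. Fix $p$ so small that the bound in
Lemma~\ref{lem:rigid} is less than $\epsilon'n$. Let $j\ge p^{-2}$ be large
enough that Lemma~\ref{lem:hash} applies, $2/j<3^{-K}$ and $R>j+1$. These
choices do not depend on the length of the code. A code violating part 2 would
give \eqref{eq:r1}--\eqref{eq:r4}, and hence an arrangement on $n$ slots with
fewer than $\epsilon'n$ irregular slots. This contradicts
Lemma~\ref{lem:tiles}, and Theorem~\ref{thm:dist} is proved.

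\section{Uncomputability of the Reliability Function\label{sec:main}}

We now turn the norm into a noise distribution. The resulting gap is in both
the rate and the exponent, so it does not depend on any continuity property of
the reliability function.

\begin{thm}\label{thm:rel}
There is an algorithm that, given a Turing machine $M$ and an integer
$j\ge3$, outputs a positive rational additive channel $W_j$ and positive
integers $R_j,E_j$ such that:
\begin{enumerate}
\item If $M$ halts, then $\underline E_{W_j}(R_j)\ge E_j$ for every $j$, and
this exponent is achieved by linear codes.
\item If $M$ does not halt, then $\overline E_{W_j}(R_j-j)\le E_j-j$ for all
sufficiently large $j$.
\end{enumerate}
\end{thm}

\begin{IEEEproof}
Take $k,R,\Gamma$ and the norm from Theorem~\ref{thm:dist}. Let $L:=6k+2j$,
and define
\[
\Pb(Z=z):=\frac{4^{-L\|z\|}}{\sum_{z'}4^{-L\|z'\|}},\qquad
R_j:=R,\qquad E_j:=L(3\Gamma+1)-2k.
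\]
The denominator lies in $[1,2^k]$.

Suppose that $M$ halts. By the triangle inequality, for every letter $v$,
\[
\sum_z\sqrt{\Pb(Z=z)\Pb(Z=z+v)}\le2^k2^{-L\|v\|}.
\]
Use a code of length $n$ from part 1 of Theorem~\ref{thm:dist} with maximum
likelihood decoding. It has at most $2^{kn}$ words. By the union and
Bhattacharyya bounds, its error probability is at most
$2^{2kn}2^{-L(3\Gamma+1)n}=2^{-E_jn}$. For other lengths, leave fewer than
$n_0$ coordinates unused. The rate is still at least $R$ for large lengths,
and the limiting exponent is unchanged.

Suppose that $M$ does not halt and $j$ is large. Consider a code with at least
$2^{(R-j)n}$ messages and average error probability $P_e$. At least half of
the messages have error probability at most $2P_e$. By part 2 of
Theorem~\ref{thm:dist}, two of them have codewords $x,x'$ (possibly equal) at
distance at most $\Delta:=(3\Gamma+1/2)n$.

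Changing $x$ into $x'$ one letter at a time, we find a word $y$ within
distance $\Delta/2+4\Gamma$ of both. Under either input, the output is $y$
with probability at least $2^{-kn}2^{-L\Delta-8L\Gamma}$. On this output, the
decoder is wrong for at least one of the two messages. Hence
$2P_e\ge2^{-kn-L\Delta-8L\Gamma}$, and
\[
\overline E_{W_j}(R-j)\le L(3\Gamma+1/2)+k=E_j-j.
\]
\end{IEEEproof}

\begin{cor}\label{cor:approx}
Fix any integer $c\ge1$. There is no algorithm that, given a positive rational
additive channel $W$ and a positive integer $R$, outputs a rational number in
$[\underline E_W(R)-c,\ \overline E_W(R)+c]$. The same holds for the
reliability function of linear codes.
\end{cor}

\begin{IEEEproof}
Given $M$, run such an algorithm on $(W_j,R_j)$ for $j=3,4,\ldots$, and stop
when an output is less than $E_j-c$. If $M$ halts, this never happens.
Otherwise it happens for some large $j>2c$, since $\overline E_W$ is
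nonincreasing. The set of non-halting machines would then be recursively
enumerable, which is false. Both parts of Theorem~\ref{thm:rel} apply to
linear codes, so the same argument covers them.
\end{IEEEproof}

In particular, every computable lower bound on the reliability function falls
short by an arbitrarily large amount on some channels. This includes the
expurgated bound \cite{gallager} applied to $l$ channel uses at a time, for
any $l$ that is a computable function of the channel and the rate.

\section{Uncomputability of Related Problems\label{sec:related}}

The same construction has three further consequences.

\begin{cor}
Given a norm on $\F_2^k$ and a rational $\delta>0$, let $A(n,\delta)$ be the
largest size of a code of length $n$ and minimum distance at least $\delta n$.
For every fixed $c$, no algorithm approximates
$\limsup_nn^{-1}\log A(n,\delta)$ with error at most $c$. The same holds for
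the lower limit, and for linear codes.
\end{cor}

\begin{IEEEproof}
Apply Theorem~\ref{thm:dist} with $\delta=3\Gamma+3/4$. If $M$ halts, padding
codes with zero coordinates shows that each of these quantities is at least
$R$ for every $j$. Otherwise each is at most $R-j$ for large $j$. Now argue as
in Corollary~\ref{cor:approx}.
\end{IEEEproof}

\begin{cor}
Let $\mathcal B$ be a recursively enumerable set of triples $(W,R,E)$, each
satisfying $\underline E_W(R)<E$, where $W$ is a positive rational additive
channel and $R,E$ are integers. For every $c>0$, there is such a triple
outside $\mathcal B$ with $\overline E_W(R-c)\le E-c$.
\end{cor}

\begin{IEEEproof}
Otherwise, by Theorem~\ref{thm:rel}, $M$ does not halt if and only if
$(W_j,R_j,E_j)\in\mathcal B$ for some $j$. This would make non-halting
recursively enumerable.
\end{IEEEproof}

\begin{cor}
Assume that ZFC is consistent. For every $c>0$, there are a positive rational
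additive channel $W$ and integers $R,E$ such that
$\overline E_W(R-c)\le E-c$, but ZFC does not prove $\underline E_W(R)<E$.
\end{cor}

\begin{IEEEproof}
Let $M$ search for a contradiction in ZFC. It does not halt, so
$(W_j,R_j,E_j)$ satisfies the first assertion for large $j\ge c$. Part 1 of
Theorem~\ref{thm:rel} is provable in ZFC. Hence a proof of
$\underline E_{W_j}(R_j)<E_j$ would prove that $M$ does not halt, contrary to
G\"odel's second incompleteness theorem.
\end{IEEEproof}

\begin{thebibliography}{99}

\bibitem{elias} P.~Elias, ``Coding for noisy channels,'' \emph{IRE Convention
Record}, part 4, 1955.

\bibitem{gallager} R.~G. Gallager, ``A simple derivation of the coding theorem
and some applications,'' \emph{IEEE Trans. Inf. Theory}, vol.~11, 1965.

\bibitem{sgb} C.~E. Shannon, R.~G. Gallager, and E.~R. Berlekamp, ``Lower
bounds to error probability for coding on discrete memoryless channels, I and
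II,'' \emph{Information and Control}, vol.~10, 1967.

\bibitem{mrrw} R.~J. McEliece, E.~R. Rodemich, H.~Rumsey, and L.~R. Welch,
``New upper bounds on the rate of a code via the Delsarte--MacWilliams
inequalities,'' \emph{IEEE Trans. Inf. Theory}, vol.~23, 1977.

\bibitem{litsyn} S.~Litsyn, ``New upper bounds on error exponents,''
\emph{IEEE Trans. Inf. Theory}, vol.~45, 1999.

\bibitem{barg} A.~Barg and A.~McGregor, ``Distance distribution of binary
codes and the error probability of decoding,'' \emph{IEEE Trans. Inf. Theory},
vol.~51, 2005.

\bibitem{dalai} M.~Dalai, ``Elias bound for general distances and stable sets
in edge-weighted graphs,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015.

\bibitem{typewriter} M.~Dalai and Y.~Polyanskiy, ``Bounds on the reliability
function of typewriter channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~64,
2018.

\bibitem{manin} Yu.~I. Manin, ``A computability challenge: asymptotic bounds
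for error-correcting codes,'' in \emph{Computation, Physics and Beyond},
Springer, 2012.

\bibitem{li} C.~T. Li, ``The undecidability of conditional affine information
inequalities and conditional independence implication with a binary
constraint,'' arXiv:2104.05634, 2021.

\bibitem{linc} C.~T. Li, ``Undecidability of network coding, conditional
information inequalities, and conditional independence implication,''
\emph{IEEE Trans. Inf. Theory}, vol.~69, 2023.

\bibitem{ky} L.~K\"uhne and G.~Yashfe, ``On entropic and almost multilinear
representability of matroids,'' arXiv:2206.03465, 2022.

\bibitem{yashfe} G.~Yashfe, ``On the recognition problem for limits of entropy
functions,'' arXiv:2509.06302, 2025.

\bibitem{elkouss} D.~Elkouss and D.~P\'erez-Garc\'ia, ``Memory effects can
make the transmission capability of a communication channel uncomputable,''
\emph{Nature Communications}, vol.~9, 2018.

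\bibitem{agarwal} M.~Agarwal, ``Non-existence of certain kind of finite-letter
mutual information characterization for a class of time-invariant Markoff
channels,'' arXiv:1804.05977, 2018.

\bibitem{bsp} H.~Boche, R.~F. Schaefer, and H.~V. Poor, ``Shannon meets
Turing: Non-computability and non-approximability of the finite state channel
capacity,'' arXiv:2008.13270, 2020.

\bibitem{bmz} A.~Bhattacharyya, A.~Mehta, and Y.~Zhao, ``On the undecidability
of quantum channel capacities,'' arXiv:2601.22471, 2026.

\bibitem{bd} H.~Boche and C.~Deppe, ``Computability of the channel reliability
function and related bounds,'' arXiv:2101.09754, 2021.

\bibitem{al1} L.~Bowen, M.~Chapman, A.~Lubotzky, and T.~Vidick, ``The
Aldous--Lyons conjecture I: Subgroup tests,'' arXiv:2408.00110.

\bibitem{al2} L.~Bowen, M.~Chapman, and T.~Vidick, ``The Aldous--Lyons
conjecture II: Undecidability,'' arXiv:2501.00173.

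\bibitem{mipre} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen,
``$\mathrm{MIP}^*=\mathrm{RE}$,'' arXiv:2001.04383, 2020.

\bibitem{lovasz} L.~Lov\'asz, ``On the Shannon capacity of a graph,''
\emph{IEEE Trans. Inf. Theory}, vol.~25, 1979.

\bibitem{alon} N.~Alon, ``The Shannon capacity of a union,''
\emph{Combinatorica}, vol.~18, 1998.

\bibitem{cg} B.~Chor and O.~Goldreich, ``Unbiased bits from sources of weak
randomness and probabilistic communication complexity,'' \emph{SIAM J.
Comput.}, vol.~17, 1988.

\bibitem{glmwz} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman,
``Rectangles are nonnegative juntas,'' \emph{SIAM J. Comput.}, vol.~45, 2016.

\bibitem{fkn} E.~Friedgut, G.~Kalai, and A.~Naor, ``Boolean functions whose
Fourier transform is concentrated on the first two levels,'' \emph{Adv. Appl.
Math.}, vol.~29, 2002.

\bibitem{and} Y.~Filmus, N.~Lifshitz, D.~Minzer, and E.~Mossel, ``AND testing
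and robust judgement aggregation,'' in \emph{Proc. STOC}, 2020.

\end{thebibliography}
\end{document}
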